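\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{mathrsfs}
\usepackage{paralist}
\usepackage{hyperref}

\DeclareMathOperator{\ind}{ind}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\cU}{\mathscr U}
\newcommand{\cB}{\mathscr B}
\newcommand{\cD}{\mathscr D}
\newcommand{\cW}{\mathscr W}
\newcommand{\one}{\mathbf 1}
\newcommand*{\Ptens}{\mathbin{\widehat\otimes}}
\newenvironment{mycompactenum}{\pltopsep=5pt\begin{compactenum}[\upshape (i)]}%
{\end{compactenum}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}

\title[The Bierstedt--Schmets problem]{Separable injectivity\\
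and the Bierstedt--Schmets problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Bierstedt--Schmets problem asks whether $C(K,E)$ is bornological for every
compact space $K$ and every LB-space $E$. We construct a complete LB-space for
which the answer is negative for every infinite $K$. We also show that $C(K,E)$
is bornological for all Montel LB-spaces $E$ if and only if the Banach space
$C(K)$ is separably injective. In particular, there is a Montel counterexample
for $K=[0,1]$. As applications, we obtain a compact operator into a complete
LB-space that does not factor through a Montel LB-space, and we show that the
completed projective tensor product of a Montel LB-space and a Banach space need
not be bornological.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with the spaces $C(K,E)$ of continuous functions on a compact
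space $K$ with values in an LB-space $E=\ind_n E_n$, that is, in a countable
inductive limit of Banach spaces. Typical LB-spaces are K\"othe co-echelon
spaces, spaces of holomorphic germs, and strong duals of Fr\'echet--Montel
spaces. All LB-spaces are bornological, so the continuity of a linear map on such
a space can be checked on bounded sets. The \emph{Bierstedt--Schmets problem}
asks whether $C(K,E)$ always inherits this property (see
\cite{Schmets,DD1,FW}). For complete $E$, this is the same as asking whether
$C(K,E)$ is again an LB-space.

The difficulty is that $C(K,E)$ is very close to being an LB-space. It contains
$\ind_n C(K,E_n)$ as a dense topological subspace \cite{Mujica,Schmets}, and so
it is always a barrelled DF-space. We show that the answer is nevertheless
negative, and we determine the compact spaces for which it is positive. The space
$C(K,E)$ is bornological for all complete LB-spaces $E$ only if $K$ is finite. It
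is bornological for all Montel LB-spaces $E$ if and only if $C(K)$ is separably
injective. For metrizable $K$, this means that some derived set of $K$ of finite
order is empty. Thus the answer is negative already for continuous curves in a
Montel LB-space.

The earlier results on the problem that we know of are all positive. The density
theorem quoted above settles the case where each compact subset of $E$ is compact
in some $E_n$. Dierolf and Doma\'nski \cite{DD1} considered the following three
statements:
\begin{itemize}
\item[(a)] every regular LB-space is complete;
\item[(b)] every operator between complete LB-spaces that takes bounded sets to
relatively compact sets factors through a Montel LB-space;
\item[(c)] $C(\beta\N,E)$ is bornological for every complete LB-space $E$.
\end{itemize}
They proved that (a)$\Rightarrow$(b)$\Rightarrow$(c), and that $C(\beta\N,E)$ is
bornological if $E$ is Montel. The question whether (a) holds is attributed to
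Grothendieck; see \cite{Bier,Wegner} for its history. Since (c) is the weakest of
the three statements, a counterexample to (a) or (b) would not decide it, whereas
our counterexample to (c) refutes all of them. Further positive results, in
particular for null sequences and for co-echelon spaces, are in
\cite{DD2,Dom,FW}. The parallel question for completed projective tensor products
was studied by Mangino \cite{Mangino}.

Our approach has a parallel in the work of Pirkovskii and Piszczek \cite{PP} on flat
DF-modules. In \cite[Theorem 3.12]{PP} they combine the exponential law with a
theorem of Palamodov \cite{Pal} in order to convert a topological property of
DF-spaces into an extension problem for operators with values in the injective
Banach spaces $\ell_\infty(S)$. We make a conversion of the same kind for the
property of being bornological, with an arbitrary Banach space $Y$ in place of
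$\ell_\infty(S)$. If $E=F'$ is Montel, then the exponential law identifies
$C(K,E)$ with $L(F,Y)$ for $Y=C(K)$, and $L(F,Y)$ is bornological as soon as
$Y$-valued operators can be extended from subspaces of separable Banach spaces.
The main point is the converse. We encode an arbitrary separable extension
problem in a Fr\'echet--Montel space by means of two-index weights. Such weights
go back to K\"othe and Grothendieck \cite[\S31]{K1}, and they also underlie
\cite[Example 5.6]{PP}.

Related ways of assembling locally convex spaces from pairs of Banach spaces
appear in the constructions of Moscatelli type \cite{BD} and in the
counterexamples of Taskinen \cite{Task} and Peris \cite{Peris} to Grothendieck's
problem of topologies. Counterexamples of the latter kind lead to spaces $L(F,Y)$
that are not DF-spaces, which cannot happen for $Y=C(K)$ and $F$ Montel.

Section~\ref{sect:prelim} fixes the notation and collects the facts that we need.
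In Section~\ref{sect:operators} we construct the Fr\'echet--Montel spaces just
mentioned and use them to characterize separably injective Banach spaces
(Theorem~\ref{thm:operators}). Section~\ref{sect:BS} contains the solution of the
Bierstedt--Schmets problem for Montel spaces (Theorem~\ref{thm:montel}) and for
complete spaces (Theorem~\ref{thm:complete}). In Section~\ref{sect:examples} we
consider particular compact spaces and give the counterexamples on factorization
(Proposition~\ref{prop:factor}) and on projective tensor products
(Theorem~\ref{thm:tensor}).

We refer to \cite{K1,K2,MV} for locally convex spaces, to \cite{Bier} for
inductive limits, to \cite{ACCGM} for separably injective spaces, and to
\cite{DU,Ryan} for integral operators.

\section{Notation and Preliminaries}
\label{sect:prelim}

We use real scalars. The proofs in Sections~\ref{sect:operators}
and~\ref{sect:BS} are equally valid over $\mathbb C$, and all our counterexamples
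can be complexified. Compact spaces and locally convex spaces (lcs's) are
Hausdorff, and $\N=\{1,2,\dots\}$. The closed unit ball of a Banach space $X$ is
$B_X$, and $s$ is the Fr\'echet--Montel space of rapidly decreasing sequences.

Given lcs's $F$ and $Y$, the space $L(F,Y)$ of continuous linear maps carries the
topology of uniform convergence on bounded sets, and $F'=L(F,\R)$. If $F$ is a
Fr\'echet space, then the bounded subsets of $L(F,Y)$ are exactly the
equicontinuous ones. The space $C(K,E)$ carries the topology of uniform
convergence, and $\Ptens$ is the completed projective tensor product.

An lcs is \emph{bornological} if each absolutely convex set that absorbs all
bounded sets is a $0$-neighbourhood. A linear functional is \emph{bounded} if it
is bounded on each bounded set. On a bornological space, all bounded functionals
are continuous. An \emph{LB-space} is an lcs which is the inductive limit of an
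increasing sequence of Banach spaces with continuous inclusions. It is
\emph{regular} if each bounded set is contained and bounded in some step. We use
the following standard facts.
\begin{itemize}
\item[(F1)] Each bounded subset of an LB-space lies in the closure of a bounded
subset of some step. An LB-space in which all bounded Cauchy nets converge is
complete \cite[\S29.5]{K1}.
\item[(F2)] Fr\'echet--Montel spaces are separable, and their strong duals are
exactly the Montel LB-spaces. On each bounded subset of such a dual, the strong
and weak$^*$ topologies coincide and are metrizable (see
\cite[\S\S27.2 and 29.4]{K1}).
\item[(F3)] If $E$ is a DF-space and $X$ is a Banach space, then each bounded
subset of $E\Ptens X$ lies in the closed convex hull of
$\{e\otimes u: e\in\cD,\ u\in B_X\}$ for some bounded set $\cD\subset E$
\cite[41.4.(7)]{K2}.
\end{itemize}

The following form of the exponential law is well known.

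\begin{prop}
\label{prop:exp}
Let $F$ be a Fr\'echet--Montel space, and let $K$ be compact. Then
\[
C(K,F')\to L(F,C(K)),\qquad f\mapsto\bigl(x\mapsto\langle x,f(\cdot)\rangle\bigr),
\]
is a topological isomorphism.
\end{prop}
\begin{proof}
If $f\in C(K,F')$, then $f(K)$ is equicontinuous, so the associated operator is
continuous. Conversely, if $R\in L(F,C(K))$, then $t\mapsto R'\delta_t$ is
weak$^*$ continuous and has bounded range. By (F2), it belongs to $C(K,F')$. Both
topologies are given by the seminorms
$\sup_{t\in K}\sup_{x\in B}|\langle x,f(t)\rangle|$, where $B\subset F$ is
bounded.
\end{proof}

By a \emph{separable pair} $Z\subset W$ we mean a separable Banach space $W$
together with a closed subspace $Z$.

\begin{definition}
A Banach space $Y$ is \emph{separably injective} if the restriction map
$L(W,Y)\to L(Z,Y)$ is onto for every separable pair $Z\subset W$.
\end{definition}

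\begin{example}
\label{example:c0}
The spaces $\ell_\infty(S)$ are separably injective by the Hahn--Banach theorem,
and $c_0$ is separably injective by Sobczyk's theorem \cite{Sob}. By Zippin's
theorem \cite{Zippin}, each infinite-dimensional separable Banach space that is
separably injective is isomorphic to $c_0$.
\end{example}

We end this section with two standard observations.

\begin{lemma}
\label{lemma:constant}
If $Y$ is separably injective, then there is $\lambda\ge1$ such that, for every
separable pair $Z\subset W$, each $T\in L(Z,Y)$ has an extension to $W$ of norm
at most $\lambda\|T\|$.
\end{lemma}
\begin{proof}
Otherwise there are separable pairs $Z_j\subset W_j$ and norm one operators
$T_j\colon Z_j\to Y$ with no extension of norm at most $j$. Then the operator
$(z_j)\mapsto\sum_jT_jz_j$ on the $\ell_1$-sum of the spaces $Z_j$ does not
extend to the $\ell_1$-sum of the spaces $W_j$.
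\end{proof}

\begin{lemma}
\label{lemma:psi}
Let $\rho\colon P\to Q$ be a bounded operator between Banach spaces. If $\rho$ is
not onto, then there are $\psi_m\in Q'$ and $T_m\in Q$ such that
\begin{equation}
\label{psi}
\|\psi_m\|=1,\quad \|\psi_m\circ\rho\|\le m^{-m},\quad
\|T_m\|\le2,\quad \psi_m(T_m)=1\qquad(m\in\N).
\end{equation}
\end{lemma}
\begin{proof}
Since $\rho$ is not onto, $\rho'$ is not bounded below. This gives $\psi_m$, and
$T_m$ exists because $\|\psi_m\|=1$.
\end{proof}

\section{Separable Injectivity and Spaces of Operators}
\label{sect:operators}

Let $Z\subset W$ be a separable pair. For $m\in\N$ let $G_m=Z\times W^m$. We
write the elements of $G_m$ as $g=(z,w_1,\dots,w_m)$. For $1\le n\le m$ put
\begin{equation}
\label{q}
q_{n,m}(g)=\|z\|+m^n\sum_{k=1}^{n-1}\|w_k-z\|+\sum_{k=n}^m k^n\|w_k\|.
\end{equation}
Each $q_{n,m}$ is a norm that defines the product topology of $G_m$.

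\begin{lemma}
\label{lemma:ineq}
For each $g=(z,w_1,\dots,w_m)\in G_m$ we have
\begin{align}
\|z\|&\le\frac1k\,q_{1,m}(g)+\frac1m\,q_{k+1,m}(g) &&(1\le k<m),\label{ineq1}\\
q_{n,m}(g)&\le l^{n+1}\|z\|+\frac1l\,q_{l,m}(g) &&(1\le n<l\le m).\label{ineq2}
\end{align}
\end{lemma}
\begin{proof}
We have $k\|w_k\|\le q_{1,m}(g)$ and $m\|w_k-z\|\le q_{k+1,m}(g)$, which gives
\eqref{ineq1}. To prove \eqref{ineq2}, use the estimate
$k^n\|w_k\|\le l^n\|z\|+m^n\|w_k-z\|$ for $n\le k<l$. Since
$1+(l-1)l^n\le l^{n+1}$, we obtain
\[
q_{n,m}(g)\le l^{n+1}\|z\|+m^n\sum_{k=1}^{l-1}\|w_k-z\|+\sum_{k=l}^mk^n\|w_k\|.
\]
It remains to note that $k^n\le k^l/l$ for all $k\ge l$, including $k=m$.
\end{proof}

Choose dense sequences $(\zeta_i)$ in $B_Z$ and $(\omega_i)$ in $B_W$, and define
\[
\alpha\colon s\to Z,\quad \alpha\xi=\sum_i\xi(i)\zeta_i,\qquad\qquad
\beta\colon s\to W,\quad \beta\xi=\sum_i\xi(i)\omega_i.
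\]
These operators are continuous and have dense range. Hence the same is true of
\[
\gamma_m\colon H_m:=s^{m+1}\to G_m,\qquad
\gamma_m(\xi_0,\dots,\xi_m)=(\alpha\xi_0,\beta\xi_1,\dots,\beta\xi_m).
\]

\begin{definition}
We let
\[
F(Z,W)=\Bigl\{x=(x_m)\in\prod_{m\in\N}H_m :
p_n(x):=\sum_{m\ge n}q_{n,m}(\gamma_mx_m)<\infty\ \text{ for all } n\in\N\Bigr\},
\]
with the topology generated by the product topology and the seminorms $p_n$. For
$x\in F(Z,W)$, the $Z$-component of $\gamma_mx_m$ is denoted by $z_m(x)$.
\end{definition}

Each $p_n$ is lower semicontinuous on the Fr\'echet space $\prod_mH_m$, so
$F(Z,W)$ is a Fr\'echet space. We regard each $H_m$ as a subspace of $F(Z,W)$.
The induced topology is the original topology of $H_m$.

\begin{prop}
\label{prop:montel}
For each bounded set $B\subset F(Z,W)$ we have
\begin{equation}
\label{tails}
\ve_M(B):=\sup_{x\in B}\sum_{m\ge M}\|z_m(x)\|\to0\qquad(M\to\infty).
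\end{equation}
Moreover, $F(Z,W)$ is a Montel space.
\end{prop}
\begin{proof}
Let $c_n=\sup_{x\in B}p_n(x)$. Summing \eqref{ineq1} over $m\ge M$, we get
\[
\ve_M(B)\le\frac{c_1}k+\frac{c_{k+1}}M\qquad(M>k).
\]
Letting first $M\to\infty$ and then $k\to\infty$ gives \eqref{tails}.

Let $Q_Mx$ be obtained from $x$ by replacing $x_1,\dots,x_{M-1}$ with zeros. By
\eqref{ineq2},
\[
\sup_{x\in B}p_n(Q_Mx)\le l^{n+1}\ve_M(B)+\frac{c_l}{l}\qquad(n<l\le M).
\]
To control the last term, we use a sharper form of this estimate in which the
large indices $k$ are compared with $p_{n+1}$. For $n<l\le m$, the displayed
inequality in the proof of Lemma~\ref{lemma:ineq} gives
\[
q_{n,m}(g)\le l^{n+1}\|z\|+\frac1m\,q_{l,m}(g)+\frac1l\,q_{n+1,m}(g),
\]
because $m^n\le m^l/m$, and because $k^n\le k^{n+1}/l$ for $k\ge l\ge n+1$. Hence
\[
\sup_{x\in B}p_n(Q_Mx)\le l^{n+1}\ve_M(B)+\frac{c_l}{M}+\frac{c_{n+1}}{l}
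\qquad(n<l\le M).
\]
Letting first $M\to\infty$ and then $l\to\infty$, we see that $p_n(Q_Mx)\to0$
uniformly on $B$ for each $n$. Each fixed coordinate of $Q_Mx$ is eventually
zero, so $Q_M\to0$ uniformly on $B$ in the topology of $F(Z,W)$. For every $M$,
the set $(1-Q_M)(B)$ is bounded in the Montel space $\prod_{m<M}H_m$, and hence
is precompact. Therefore $B$ is precompact.
\end{proof}

We now describe the restrictions of an operator on $F(Z,W)$ to the spaces $H_m$
for large $m$.

\begin{lemma}
\label{lemma:components}
Let $Y$ be a Banach space, and let $\cD\subset L(F(Z,W),Y)$ be bounded. There are
$n\in\N$ and $C>0$ with the following property. For each $R\in\cD$ and each
$m\ge n$ there exist $R_{m,0}\in L(Z,Y)$ and $R_{m,1},\dots,R_{m,m}\in L(W,Y)$
such that
\begin{equation}
\label{components}
R(\xi_0,\dots,\xi_m)=R_{m,0}\,\alpha\xi_0+\sum_{k=1}^mR_{m,k}\,\beta\xi_k
\qquad\bigl((\xi_0,\dots,\xi_m)\in H_m\bigr)
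\end{equation}
and
\begin{equation}
\label{estimates}
\Bigl\|R_{m,0}+\sum_{k=1}^{n-1}R_{m,k}|_Z\Bigr\|\le C,\qquad
\|R_{m,k}\|\le Cm^n\quad(1\le k\le m).
\end{equation}
\end{lemma}
\begin{proof}
Since $\cD$ is equicontinuous, there are $n\in\N$, $C_0>0$ and a continuous
seminorm $r$ on $\prod_{m<n}H_m$ such that
\[
\|Rx\|\le C_0\sum_{j=1}^np_j(x)+r(x_1,\dots,x_{n-1})
\qquad(R\in\cD,\ x\in F(Z,W)).
\]
By \eqref{ineq2}, we have $q_{j,m}\le(n^n+1)q_{n,m}$ whenever $j\le n\le m$.
Letting $C=C_0n(n^n+1)$, we obtain
\[
\|Rh\|\le Cq_{n,m}(\gamma_mh)\qquad(R\in\cD,\ m\ge n,\ h\in H_m).
\]
As $\gamma_m$ has dense range, it follows that $R|_{H_m}=\widetilde R\gamma_m$
for an operator $\widetilde R\colon(G_m,q_{n,m})\to Y$ of norm at most $C$. The
restrictions of $\widetilde R$ to the factors of $G_m$ satisfy
\eqref{components}.

Given $z\in Z$, let $g=(z,w_1,\dots,w_m)$, where $w_k=z$ for $k<n$ and $w_k=0$
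for $k\ge n$. Then $q_{n,m}(g)=\|z\|$, which gives the first estimate in
\eqref{estimates}. If the only nonzero component of $g$ is $w_k$, then
$q_{n,m}(g)\le m^n\|w_k\|$. This gives the second estimate.
\end{proof}

\begin{rem}
\label{rem:unique}
Since $\alpha$ and $\beta$ have dense range, the operators $R_{m,k}$ are
determined by \eqref{components}. Thus, for each $R\in L(F(Z,W),Y)$, they are
defined for all sufficiently large $m$, do not depend on $\cD$, $n$ or $C$, and
depend linearly on $R$.
\end{rem}

\begin{theorem}
\label{thm:operators}
The following properties of a Banach space $Y$ are equivalent:
\begin{mycompactenum}
\item $Y$ is separably injective;
\item $L(F,Y)$ is bornological for every Fr\'echet--Montel space $F$;
\item for every Fr\'echet--Montel space $F$, each bounded linear functional on
$L(F,Y)$ is sequentially continuous.
\end{mycompactenum}
More precisely, if $Z\subset W$ is a separable pair and the restriction map
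$\rho\colon L(W,Y)\to L(Z,Y)$ is not onto, then {\upshape(ii)} and
{\upshape(iii)} fail for $F=F(Z,W)$.
\end{theorem}
\begin{proof}
$\mathrm{(i)\Rightarrow(ii)}$. Let $(\|\cdot\|_n)$ be a fundamental sequence of
seminorms on $F$, and let $\lambda$ be as in Lemma~\ref{lemma:constant}. Suppose
that $\cW\subset L(F,Y)$ is absolutely convex and absorbs all bounded sets. The
sets
\[
\cB_n=\{R\in L(F,Y):\|Rx\|\le\|x\|_n\text{ for all }x\in F\}
\]
are bounded, so there are $\delta_n>0$ with
$\lambda\delta_n\cB_n\subset2^{-n}\cW$. The set
\[
B=\{x\in F:\delta_n\|x\|_n\le1\text{ for all }n\in\N\}
\]
is bounded. It suffices to show that $\cW$ contains each $R\in L(F,Y)$ satisfying
$\sup_{x\in B}\|Rx\|<1$.

We claim that, for such an $R$, there is $N\in\N$ with
\begin{equation}
\label{finite}
\|Rx\|\le\max_{n\le N}\delta_n\|x\|_n\qquad(x\in F).
\end{equation}
If not, then for each $N$ there is $x^N\in F$ such that $\|Rx^N\|=1$ and
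$\delta_n\|x^N\|_n<1$ for all $n\le N$. The sequence $(x^N)$ is bounded. Since
$F$ is Montel, it has a subsequence converging to some $x$. Then $x\in B$ and
$\|Rx\|=1$, which is a contradiction.

Let $F_n$ be the Banach space associated with the seminorm $\delta_n\|\cdot\|_n$,
and let $\kappa_n\colon F\to F_n$ be the canonical map. Equip
$F_1\times\dots\times F_N$ with the maximum norm. This space is separable by
(F2). By \eqref{finite}, the rule $(\kappa_1x,\dots,\kappa_Nx)\mapsto Rx$ defines
an operator of norm at most $1$ on a subspace of it, and hence on the closure of
that subspace. Extend this operator to the whole product with norm at most
$\lambda$, and let $R_n$ be the restriction of the extension to $F_n$. Then
\[
R=\sum_{n=1}^NR_n\kappa_n\in\sum_{n=1}^N\lambda\delta_n\cB_n
\subset\sum_{n=1}^N2^{-n}\cW\subset\cW.
\]

$\mathrm{(ii)\Rightarrow(iii)}$. This is clear.

$\mathrm{(iii)\Rightarrow(i)}$. Suppose that $\rho\colon L(W,Y)\to L(Z,Y)$ is not
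onto for some separable pair $Z\subset W$. By Proposition~\ref{prop:montel},
$F=F(Z,W)$ is a Fr\'echet--Montel space. Choose $\psi_m\in L(Z,Y)'$ and
$T_m\in L(Z,Y)$ satisfying \eqref{psi}. Fix a free ultrafilter $\cU$ on $\N$, and
let
\[
\Phi(R)=\lim_{m\to\cU}\psi_m(R_{m,0})\qquad(R\in L(F,Y)).
\]
Let $\cD\subset L(F,Y)$ be bounded, and let $n$ and $C$ be given by
Lemma~\ref{lemma:components}. For $R\in\cD$ and $m\ge n$ we have
\begin{equation}
\label{bounded}
\begin{split}
|\psi_m(R_{m,0})|
&\le\Bigl|\psi_m\Bigl(R_{m,0}+\sum_{k=1}^{n-1}\rho(R_{m,k})\Bigr)\Bigr|
+\sum_{k=1}^{n-1}|(\psi_m\circ\rho)(R_{m,k})|\\
&\le C+Cn\,m^{n-m}.
\end{split}
\end{equation}
Together with Remark~\ref{rem:unique}, this shows that $\Phi$ is a well-defined
linear functional and that $|\Phi|\le C$ on $\cD$. Thus $\Phi$ is bounded.

For $M\in\N$ define
\[
S^M\colon F\to Y,\qquad S^Mx=\sum_{m\ge M}T_mz_m(x).
\]
We have $\|S^Mx\|\le2\sum_{m\ge M}\|z_m(x)\|\le2p_1(x)$. Hence $S^M\in L(F,Y)$,
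and $S^M\to0$ in $L(F,Y)$ by \eqref{tails}. On the other hand,
$(S^M)_{m,0}=T_m$ for all $m\ge M$, so $\Phi(S^M)=1$ for every $M$. Therefore
$\Phi$ is not sequentially continuous. This also proves the last assertion of the
theorem.
\end{proof}

\begin{rem}
The proof of $\mathrm{(i)\Rightarrow(ii)}$ is an adaptation of familiar arguments
involving the density condition for Fr\'echet spaces \cite{BB}. For
$Y=\ell_\infty$ and $Y=c_0$, compare \cite{BB,DD1,DD2}. The new part of the
theorem is the converse implication.
\end{rem}

\section{Continuous Functions with Values in LB-Spaces}
\label{sect:BS}

We now turn to the Bierstedt--Schmets problem. For Montel spaces, the answer
follows from the previous section.

\begin{theorem}
\label{thm:montel}
The following properties of a compact space $K$ are equivalent:
\begin{mycompactenum}
\item $C(K,E)$ is bornological for every Montel LB-space $E$;
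\item $C(K)$ is separably injective.
\end{mycompactenum}
\end{theorem}
\begin{proof}
By (F2) and Proposition~\ref{prop:exp}, the spaces in (i) are, up to isomorphism,
the spaces $L(F,C(K))$ with $F$ a Fr\'echet--Montel space. Now apply
Theorem~\ref{thm:operators}.
\end{proof}

Theorem~\ref{thm:montel} gives no counterexample when $K$ is a convergent
sequence or $K=\beta\N$. To cover all infinite $K$, we use a construction dual to
\eqref{q}, with the inclusion $c_0\to\ell_\infty$ in the role of the restriction
map $W'\to Z'$.

Let $A$ be the Banach space of all sequences $a=(a(i))$ such that $a(i)/i\to0$,
with the norm $\sup_i|a(i)|/i$. Note that $\ell_\infty\subset A$. For $m\in\N$
consider the Banach space $D_m=A\times(c_0)^m$. For
$d=(a,b_1,\dots,b_m)\in D_m$ and $1\le n\le m$ put
\begin{equation}
\label{N}
N_{n,m}(d)=\Bigl\|a+\sum_{k=1}^{n-1}b_k\Bigr\|_\infty
+\frac1m\sum_{k=1}^{n-1}\|b_k\|_\infty+\sum_{k=n}^m\frac1k\|b_k\|_\infty
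\in[0,\infty].
\end{equation}
For $n>m$ let $N_{n,m}$ be the norm of $D_m$. Each $N_{n,m}$ is lower
semicontinuous on $D_m$ and dominates a positive multiple of the norm of $D_m$.
Let
\[
\Lambda_n=\Bigl\{y=(y_m)\in\prod_{m\in\N}D_m:
\|y\|_n:=\sum_mN_{n,m}(y_m)<\infty\Bigr\}.
\]
The unit ball of $\Lambda_n$ is closed and bounded in the Fr\'echet space
$\prod_mD_m$, so $\Lambda_n$ is a Banach space. For $m>n$ we have
\[
N_{n+1,m}(d)\le N_{n,m}(d)+\|b_n\|_\infty\le(n+1)N_{n,m}(d).
\]
For each of the finitely many $m\le n$, the norm $N_{n+1,m}$ is also dominated by
a multiple of $N_{n,m}$. Hence $\Lambda_n$ is continuously included in
$\Lambda_{n+1}$, and we let
\[
\Lambda=\ind_n\Lambda_n.
\]
The inclusion of $\Lambda$ into $\prod_mD_m$ is continuous, so $\Lambda$ is
Hausdorff. We regard each $D_m$ as a subspace of $\Lambda_{m+1}$.

\begin{lemma}
\label{lemma:complete}
The LB-space $\Lambda$ is regular, separable and complete.
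\end{lemma}
\begin{proof}
The closed balls of $\Lambda_n$ are closed in $\prod_mD_m$, and hence in
$\Lambda$. By (F1), $\Lambda$ is regular. Let $P_M$ be the projection onto the
first $M$ coordinates. It is a contraction on each $\Lambda_n$, and $P_My\to y$
in $\Lambda_n$ for all $y\in\Lambda_n$. Since the spaces $D_m$ are separable, so
is $\Lambda$.

Let $(y^\mu)$ be a bounded Cauchy net in $\Lambda$. It lies in a closed ball of
some $\Lambda_n$, so it converges in $\prod_mD_m$ to an element $y\in\Lambda_n$.
Let $p$ be a continuous seminorm on $\Lambda$. The seminorm
$\tilde p=\sup_Mp\circ P_M$ is bounded on the unit ball of each step, and so is
continuous. Given $\ve>0$, choose $\mu_0$ such that
$\tilde p(y^\mu-y^\nu)\le\ve$ for $\mu,\nu\ge\mu_0$. For fixed $M$ we have
$P_My^\nu\to P_My$ in $\Lambda_{M+1}$. Hence $p(P_M(y^\mu-y))\le\ve$ for all $M$
and all $\mu\ge\mu_0$. Letting $M\to\infty$, we get $p(y^\mu-y)\le\ve$. Thus
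$y^\mu\to y$ in $\Lambda$, and $\Lambda$ is complete by (F1).
\end{proof}

Let $\one=(1,1,\dots)$, and let $u_m=(\one,0,\dots,0)\in D_m\subset\Lambda$. Note
that $\|u_m\|_1=1$.

\begin{lemma}
\label{lemma:null}
We have $u_m\to0$ in $\Lambda$.
\end{lemma}
\begin{proof}
Let $p$ be a continuous seminorm on $\Lambda$, and choose $C_n$ such that
$p\le C_n\|\cdot\|_n$ on $\Lambda_n$. Let $\one_j\in c_0$ be the indicator
function of $\{1,\dots,j\}$. For $k<m$ we have the following decomposition in
$D_m$:
\[
(\one_j,0,\dots,0)=(0,0,\dots,\one_j,\dots,0)+(\one_j,0,\dots,-\one_j,\dots,0),
\]
where the entries in the middle occupy the place of $b_k$. By \eqref{N}, the
first summand has norm $1/k$ in $\Lambda_1$, and the second has norm $1/m$ in
$\Lambda_{k+1}$. As $j\to\infty$, we have $\one_j\to\one$ in $A$, so the
left-hand side tends to $u_m$ in $\Lambda_{m+1}$. Therefore
\[
p(u_m)\le\frac{C_1}k+\frac{C_{k+1}}m\qquad(k<m).
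\]
Letting first $m\to\infty$ and then $k\to\infty$ completes the proof.
\end{proof}

For $y\in\Lambda$, denote the $A$-component of $y_m$ by $a_m(y)$.

\begin{lemma}
\label{lemma:functional}
Let $(t_m)$ be a sequence in a compact space $K$, and let $\cU$ be a free
ultrafilter on $\N$. Then
\[
\Psi(f)=\lim_{m\to\cU}\ \lim_{i\to\cU}\ a_m(f(t_m))(i)
\]
defines a bounded linear functional on $C(K,\Lambda)$.
\end{lemma}
\begin{proof}
Let $\cD\subset C(K,\Lambda)$ be bounded. Since $\Lambda$ is regular, there are
$n$ and $C$ such that $\|f(t)\|_n\le C$ for all $f\in\cD$ and $t\in K$. The
sequences $b_k$ in \eqref{N} tend to zero, so
\[
\limsup_{i\to\infty}|a_m(y)(i)|\le N_{n,m}(y_m)\le\|y\|_n
\qquad(y\in\Lambda_n,\ m\ge n).
\]
Thus, for $f\in\cD$ and $m\ge n$, the inner limit exists and has modulus at most
$C$. It follows that $\Psi$ is well defined and linear, and that $|\Psi|\le C$
on~$\cD$.
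\end{proof}

\begin{theorem}
\label{thm:complete}
The following properties of a compact space $K$ are equivalent:
\begin{mycompactenum}
\item $C(K,E)$ is bornological for every complete LB-space $E$;
\item $C(K,\Lambda)$ is bornological;
\item $K$ is finite.
\end{mycompactenum}
\end{theorem}
\begin{proof}
$\mathrm{(iii)\Rightarrow(i)}$ is clear, and $\mathrm{(i)\Rightarrow(ii)}$
follows from Lemma~\ref{lemma:complete}.

$\mathrm{(ii)\Rightarrow(iii)}$. If $K$ is infinite, then it contains a sequence
of pairwise disjoint nonempty open sets $U_m$. Choose $t_m\in U_m$ and continuous
functions $h_m\colon K\to[0,1]$ such that $h_m(t_m)=1$ and $h_m=0$ outside $U_m$.
Let
\[
f_M(t)=\sum_{m\ge M}h_m(t)u_m\qquad(t\in K,\ M\in\N).
\]
At each point at most one term is nonzero, so
$\sup_tp(f_M(t))\le\sup_{m\ge M}p(u_m)$ for each continuous seminorm $p$ on
$\Lambda$. By Lemma~\ref{lemma:null}, the series converges uniformly, so
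$f_M\in C(K,\Lambda)$, and $f_M\to0$. The bounded functional $\Psi$ of
Lemma~\ref{lemma:functional} satisfies $\Psi(f_M)=1$ for all $M$, because
$f_M(t_m)=u_m$ for $m\ge M$. Hence $\Psi$ is discontinuous, and $C(K,\Lambda)$ is
not bornological.
\end{proof}

\section{Examples and Applications}
\label{sect:examples}

We first apply Theorem~\ref{thm:montel} to some particular compact spaces.

\begin{example}
\label{example:interval}
Let $Z=C[0,1]$. Let $W$ be the closed linear span in $\ell_\infty([0,1])$ of $Z$
and of the indicator functions $\chi_r$ of the intervals $[r,1]$, where
$r\in(0,1)$ is rational. Then $E=F(Z,W)'$ is a Montel LB-space such that
$C([0,1],E)$ is not bornological.

By Theorem~\ref{thm:operators} and Proposition~\ref{prop:exp}, it suffices to
check that there is no bounded projection $P$ of $W$ onto $Z$. We recall the
classical argument. If $P$ exists, then $g_r=(1-P)\chi_r$ has a jump of size $1$
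at $r$. Hence each open interval around $r$ contains an open interval, not
containing $r$, on which $g_r>1/3$ or on which $-g_r>1/3$. Repeating this step
inside the new interval, we find distinct $r_1,\dots,r_n$ and signs $\sigma_i$
with $\|\sum_i\sigma_ig_{r_i}\|\ge n/3$. But $\sum_i\sigma_i\chi_{r_i}$ is within
distance $1$ of a continuous function, so
$\|\sum_i\sigma_ig_{r_i}\|\le\|1-P\|$. This is impossible for large $n$.
\end{example}

\begin{example}
\label{example:metrizable}
Let $K$ be infinite, compact and metrizable. By Example~\ref{example:c0}, $C(K)$
is separably injective if and only if it is isomorphic to $c_0$. By \cite{BP},
this happens if and only if the $n$th derived set $K^{(n)}$ is empty for some
$n\in\N$. This condition is therefore necessary and sufficient for $C(K,E)$ to be
bornological for all Montel LB-spaces $E$. It holds for the ordinal intervals
$[0,\omega^n]$ and fails for $[0,\omega^\omega]$.
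\end{example}

\begin{example}
If $K$ is a compact F-space, then $C(K)$ is separably injective
\cite[Chapter 2]{ACCGM}. Hence $C(K,E)$ is bornological for all Montel LB-spaces
$E$. This covers $K=\beta\N\setminus\N$, as well as the case $K=\beta\N$ treated
in \cite{DD1}.
\end{example}

By Theorem~\ref{thm:complete} and \cite{DD1}, statement (b) of the Introduction
is false. We can also exhibit an explicit counterexample.

\begin{prop}
\label{prop:factor}
The operator $T\colon\ell_1\to\Lambda$, $T\xi=\sum_m\xi(m)u_m$, takes the unit
ball to a relatively compact set, but does not factor through a Montel LB-space.
\end{prop}
\begin{proof}
The operator $T$ is a contraction from $\ell_1$ to $\Lambda_1$. The set
$T(B_{\ell_1})$ lies in the closed absolutely convex hull of the null sequence
$(u_m)$, which is compact because $\Lambda$ is complete.

Suppose that $T=RS$, where $S\in L(\ell_1,E)$, $R\in L(E,\Lambda)$, and $E$ is a
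Montel LB-space. Let $(e_m)$ be the unit vector basis of $\ell_1$. By (F2), some
subsequence $(Se_{m_j})$ converges to an element $v\in E$, and
$Rv=\lim_ju_{m_j}=0$. Thus $v_j=Se_{m_j}-v$ tends to $0$ in $E$, and
$Rv_j=u_{m_j}$.

Let $K=\N\cup\{\infty\}$, and define $\Psi$ as in Lemma~\ref{lemma:functional},
with $t_m=m$ and with an ultrafilter containing $\{m_j:j\in\N\}$. Then
$g\mapsto\Psi(R\circ g)$ is a bounded functional on $C(K,E)$. It is continuous by
Theorem~\ref{thm:montel}, since $C(K)\cong c_0$. Let $g_N(m_j)=v_j$ for $j\ge N$,
and let $g_N=0$ elsewhere on $K$. Then $g_N\to0$ in $C(K,E)$, while
$\Psi(R\circ g_N)=1$ for all $N$. This is a contradiction.
\end{proof}

Our last goal is to show that the spaces $F(Z,W)$ also give a counterexample for
the projective tensor product. For this we replace bounded operators by integral
ones. Let $I(Z,Y)$ be the Banach space of operators $Z\to Y$ that are integral in
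Grothendieck's sense, with the integral norm $\|\cdot\|_I$. Its unit ball is the
polar of the unit ball of the injective tensor product $Z\otimes_\ve Y'$. By the
bipolar theorem, it has the following description.
\begin{itemize}
\item[(F4)] The unit ball of $I(Z,Y)$ is the closure in $L(Z,Y)$, for the
topology of pointwise norm convergence, of the convex hull of the operators
$z'\otimes y$ with $z'\in B_{Z'}$ and $y\in B_Y$.
\end{itemize}

The next lemma is a combination of known results.

\begin{lemma}
\label{lemma:integral}
There are a separable pair $Z\subset W$ and a separable Banach space $Y$ such
that the restriction map $\rho\colon I(W,Y)\to I(Z,Y)$ is not onto.
\end{lemma}
\begin{proof}
Figiel and Johnson \cite{FJ} constructed a Banach space $Z$ with separable dual
and a non-nuclear operator $T\colon Z\to Z$ whose adjoint is nuclear. Since $T'$
is integral, so is $T$. Let $Y=Z$, and embed $Z$ isometrically into $W=C[0,1]$.
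Each integral operator on $C[0,1]$ is absolutely summing, and hence is Pietsch
integral \cite[Section VI.3]{DU}. So, if $T$ had an integral extension to $W$,
then $T$ would be Pietsch integral. But each Pietsch integral operator on a space
whose dual has the Radon--Nikod\'ym property is nuclear \cite{Alencar}, and
separable duals have this property.
\end{proof}

\begin{theorem}
\label{thm:tensor}
There are a Montel LB-space $E$ and a separable Banach space $X$ such that
$E\Ptens X$ is not bornological.
\end{theorem}
\begin{proof}
Take $Z$, $W$, $Y$ and $\rho$ from Lemma~\ref{lemma:integral}, and choose
$\psi_m\in I(Z,Y)'$ and $T_m\in I(Z,Y)$ satisfying \eqref{psi} for the integral
norms. Let $F=F(Z,W)$, $E=F'$ and $X=c_0(Y)$. Denote the coordinate embeddings
and projections of $X$ by $\iota_m\colon Y\to X$ and $\pi_m\colon X\to Y$. Since
$L(F,X)$ is complete, there is a continuous linear map
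\[
J\colon E\Ptens X\to L(F,X),\qquad J(e\otimes u)(x)=\langle x,e\rangle u.
\]
Fix a free ultrafilter $\cU$ on $\N$. We will show that
\[
\Phi(\tau)=\lim_{m\to\cU}\psi_m\bigl(\pi_m\circ(J\tau)_{m,0}\bigr)
\qquad(\tau\in E\Ptens X)
\]
is a well-defined, bounded and discontinuous linear functional.

Let $\cD\subset E$ be bounded, and let $\Gamma$ be the convex hull of
$\{e\otimes u:e\in\cD,\ u\in B_X\}$. Apply Lemma~\ref{lemma:components} to
$\cD\subset L(F,\R)$ to obtain $n$ and $C$. If $R=J(e\otimes u)$ with $e\in\cD$,
then $R_{m,k}=e_{m,k}\otimes u$ for $m\ge n$. Hence, for $R\in J(\Gamma)$ and
$m\ge n$, the estimates \eqref{estimates} hold with the integral norms.

The same is true for $R\in J(\overline\Gamma)$. Indeed, such an $R$ is the
pointwise limit of a net $(R^\mu)$ in $J(\Gamma)$. For fixed $m\ge n$ and
$0\le k\le m$, the operators $R^\mu_{m,k}$ are uniformly bounded and converge
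pointwise on the range of $\alpha$ (if $k=0$) or of $\beta$ (if $k\ge1$).
Therefore they converge pointwise everywhere. The limits satisfy
\eqref{components}, so they are the operators $R_{m,k}$, and the estimates pass
to the limit by (F4).

In particular, $\pi_mR_{m,0}\in I(Z,Y)$, and the computation \eqref{bounded}
gives
\[
|\psi_m(\pi_mR_{m,0})|\le C+Cn\,m^{n-m}\qquad(R\in J(\overline\Gamma),\ m\ge n).
\]
By (F3), each bounded subset of $E\Ptens X$ lies in a set of the form
$\overline\Gamma$. Thus $\Phi$ is well defined, linear and bounded.

We now prove that $\Phi$ is discontinuous. Let $\varphi_{m,i}\in E$ be the
functional $x\mapsto\xi_0(i)$, where $x_m=(\xi_0,\dots,\xi_m)$. For fixed $m$,
the set $\{i^2\varphi_{m,i}:i\in\N\}$ is equicontinuous. Hence the series
\[
\theta_m(T)=\sum_i\varphi_{m,i}\otimes\iota_m(T\zeta_i)\qquad(T\in L(Z,Y))
\]
converges absolutely in $E\Ptens X$, uniformly for $\|T\|\le1$. It follows that
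the linear map $\theta_m$ is continuous on the unit ball of $L(Z,Y)$ for the
topology of pointwise convergence. By the definition of $\alpha$, we have
\begin{equation}
\label{theta}
J(\theta_m(T))=\iota_m\circ T\circ z_m,\qquad
\theta_m(z'\otimes y)=(z'\circ z_m)\otimes\iota_my.
\end{equation}

For a bounded set $B\subset F$, let $\|\cdot\|_B$ be the projective tensor
product of the seminorm $e\mapsto\sup_{x\in B}|\langle x,e\rangle|$ and the norm
of $X$. These seminorms generate the topology of $E\Ptens X$. We claim that
\begin{equation}
\label{diagonal}
\Bigl\|\sum_{m=M}^N\theta_m(S_m)\Bigr\|_B\le\ve_M(B)
\qquad\text{whenever }\|S_M\|_I,\dots,\|S_N\|_I\le1.
\end{equation}
By (F4), convexity and continuity, applied to one variable at a time, it suffices
to consider $S_m=z'_m\otimes y_m$ with $z_m'\in B_{Z'}$ and $y_m\in B_Y$. As in
\cite[Lemma 2.22]{Ryan} and \cite[Lemma 4.2]{PP}, we average over the Rademacher
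functions $r_m$:
\[
\sum_{m=M}^N\theta_m(S_m)=\int_0^1\Bigl(\sum_{m=M}^Nr_m(t)\,z'_m\circ z_m\Bigr)
\otimes\Bigl(\sum_{m=M}^Nr_m(t)\,\iota_my_m\Bigr)\,dt.
\]
The first factor has modulus at most $\ve_M(B)$ on $B$, and the second has norm
at most $1$ in $c_0(Y)$. This proves \eqref{diagonal}.

By \eqref{diagonal} and \eqref{tails}, the series
$\tau_M=\sum_{m\ge M}\theta_m(T_m)$ converges in $E\Ptens X$, and
$\|\tau_M\|_B\le2\ve_M(B)$. Thus $\tau_M\to0$. On the other hand, \eqref{theta}
gives $\pi_m\circ(J\tau_M)_{m,0}=T_m$ for all $m\ge M$. Hence $\Phi(\tau_M)=1$
for every $M$, and $\Phi$ is discontinuous.
\end{proof}

\begin{rem}
Theorem~\ref{thm:tensor} shows that the complete LB-spaces are not stable under
$\Ptens$. So, unlike the complete barrelled DF-spaces, they do not form an
admissible category in the sense used in \cite[Section 2]{PP}.
\end{rem}

The space $F(Z,W)$ used in Theorem~\ref{thm:operators} depends on $Y$. We do not
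know whether a single Fr\'echet--Montel space detects separable injectivity for
all Banach spaces.

\end{document}
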